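\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{setup}[thm]{Set-Up}
\newtheorem*{convention*}{Convention}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pardeg}{pardeg}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
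\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\db}{\bar\partial}

\begin{document}

\title[Variations of Hodge structure on general curves]{A linear rank bound for variations of Hodge structure on general curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

A representation of the fundamental group of a surface of genus $g$ with $n$ punctures gives a flat holomorphic bundle for each complex structure on the surface. These bundles form an isomonodromic family over the Teichm\"uller space $\cT_{g,n}$. Biswas, Heu and Hurtubise \cite{BHH} raised the question whether the general member of such a family is semistable when the representation is irreducible. In rank two it is, by a theorem of Heu \cite{Heu}. Landesman and Litt \cite{LL} found counterexamples of large rank, and proved semistability when the rank is less than $2\sqrt{g+1}$. Since Hodge bundles are positive, they concluded that a representation which underlies a variation of Hodge structure for every complex structure is either unitary or of rank at least $2\sqrt{g+1}$.

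The known non-unitary examples, such as those obtained from the Kodaira--Parshin construction, have rank exponential in $g$. Landesman and Litt ask in the last section of \cite{LL} whether their bound is sharp. We show that it is not: both of their theorems hold up to a rank which is linear in $g$, independently of the number of punctures. The terminology in the following statement is explained in \S\ref{sec:iso}.

\begin{mainthm}\label{thm:main}
For every $\epsilon>0$ there is an integer $g_0(\epsilon)$ with the following property. Let $g\geq g_0(\epsilon)$ and $n\geq 0$. Let $(E_b)_{b\in\cT_{g,n}}$ be an isomonodromic family of parabolic bundles with irreducible monodromy and of rank
\[ r\leq \Big(\frac18-\epsilon\Big)g. \]
Then $E_b$ is parabolically semistable for all $b$ outside a proper closed analytic subset of $\cT_{g,n}$.
\end{mainthm}

The parabolic structure is allowed to be trivial, and then the conclusion is ordinary semistability. Taking instead the parabolic structure of Deligne's canonical extension, we obtain

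\begin{maincor}\label{cor:VHS}
Let $g\geq g_0(\epsilon)$ and $n\geq0$. Let $\rho$ be a complex representation, of rank at most $(\frac18-\epsilon)g$, of the fundamental group of a surface of genus $g$ with $n$ punctures. If $\rho$ is not unitary, then the points of $\cT_{g,n}$ at which $\rho$ underlies a polarizable complex variation of Hodge structure lie in a proper closed analytic subset.
\end{maincor}

The representation is not assumed to be integral, to have quasi-unipotent local monodromy, or to have a finite orbit under the mapping class group. We do not know whether the two results remain true beyond a linear range. The statement about vector bundles on which they rest is optimal up to the constant $\frac18$ (Remark~\ref{rem:sharp}).

The square root in \cite{LL} has a simple origin. If the general $E_b$ is unstable, deformation theory produces subquotients $F$ and $G$ of $E_b$ such that $\Hom(F,G)$ has negative slope, but has a section with a single simple pole at a general point. By Clifford's theorem, the rank $\rk F\cdot\rk G$ of this bundle is at least $g+1$. That estimate cannot be improved for arbitrary bundles, so one has to use that $\Hom(F,G)$ is a tensor product. We do this with $L^2$ methods.

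The argument goes as follows. Teichm\"uller space is connected, so it is enough to find one semistable member of the family. We look for it on a hyperbolic surface with a spectral gap and a large injectivity radius. By the theorem of Mehta and Seshadri, the sections above are sections of $\End\bE$, for a unitary local system $\bE$ of rank $r$. Smoothing out the pole at a point $p$ gives a section whose derivative at $p$ survives the heat flow, long after the scalar heat flow has equidistributed. On the other hand, the heat kernel of $\End\bE$ can be rearranged into a positive semi-definite matrix $M_t$ of size $r^2$ whose average trace is only $r$. The average of $\log\det(1+M_t)$ increases with $t$ and is at most $r$. This confines the possible points $p$ to a set of area about $32\pi r$, while the surface has area $4\pi(g-1)$.

The deformation-theoretic reduction and the passage from Theorem~\ref{thm:main} to Corollary~\ref{cor:VHS} follow \cite{BHH,LL}. Spectral gaps were used by Markovi\'c and To\v{s}i\'c \cite{MT} for the related Putman--Wieland conjecture. Bounding gradients by the growth of an entropy is a familiar device for random walks (see \cite{BDKY}), and $M_t$ is what is called a Choi matrix in quantum information theory. The main new ingredient is Lemma~\ref{lem:logdet}.

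Section~\ref{sec:prelim} collects the facts about parabolic bundles and heat kernels that we need. Theorem~\ref{thm:main} and Corollary~\ref{cor:VHS} are proved in Section~\ref{sec:proofs}.

\begin{convention*}
The genus is always at least $2$. A compact curve carries its metric of curvature $-1$, and a punctured curve carries the restriction of that metric. Laplacians are non-negative. For a linear map between hermitian spaces, $|\cdot|$ is the Hilbert--Schmidt norm and $\|\cdot\|_{\mathrm{op}}$ is the operator norm. For sections, $\|\cdot\|$ is the $L^2$ norm.
\end{convention*}

\section{Preliminaries}\label{sec:prelim}

Throughout this section, $C$ is a compact Riemann surface of genus $g$ and $D\subset C$ is a finite set.

\subsection{Parabolic bundles}\label{sec:par}

A \emph{parabolic structure} on a holomorphic vector bundle $E$ on $C$ is a decreasing, left continuous family of subsheaves $(E_\alpha)_{0\leq\alpha\leq1}$ with $E_0=E$ and $E_1=E(-D)$. We put
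\[ \pardeg E=\deg E+\int_0^1\operatorname{length}(E_\alpha/E_1)\,d\alpha,\qquad \mu(E)=\frac{\pardeg E}{\rk E}. \]
Subbundles and quotient bundles receive parabolic structures by taking intersections and images, and semistability and stability are defined using $\mu$. Harder--Narasimhan and Jordan--H\"older filtrations exist as usual. A homomorphism $F\to G$ is \emph{parabolic} if it maps $F_\alpha$ to $G_\alpha$ for all $\alpha$. If $F$ and $G$ are semistable and $\mu(F)>\mu(G)$, every parabolic homomorphism $F\to G$ is zero.

\begin{thm}[Mehta--Seshadri \cite{MS}; see also \cite{Simpson}]\label{thm:MS}
Let $E$ be a stable parabolic bundle and let $q\in C\setminus D$. Then $E|_{C\setminus(D\cup\{q\})}$ has a flat hermitian metric with the following behavior, where $z$ is a coordinate centered at the point in question.
\begin{enumerate}
\item Near a point of $D$, the sheaf $E_\alpha$ consists of the holomorphic sections of norm $O(|z|^\alpha)$.
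\item Near $q$, the norm is comparable to $|z|^{-\mu(E)}$ times a smooth norm on $E$.
\end{enumerate}
\end{thm}

The theorem is usually stated for $\mu(E)=0$. In general, write $-\mu(E)=k+a$ with $k\in\mathbb Z$ and $0\leq a<1$, and apply that case to $E(kq)$ with the single weight $a$ at $q$.

Diagonalizing the local monodromy at a point of $D$ gives an orthogonal holomorphic frame $e_j\in E_{\alpha_j}$ with $|e_j|=|z|^{\alpha_j}$. Consequently, a parabolic homomorphism between stable bundles, defined near $D$, is bounded near $D$ for these metrics.

\subsection{Isomonodromic families}\label{sec:iso}

Let $\cT=\cT_{g,n}$, let $\pi\colon\cC\to\cT$ be the universal curve, and let $\cD\subset\cC$ be the divisor of marked points. Since $\cT$ is contractible, $\cC\setminus\cD$ has the same fundamental group as each of its fibers.

\begin{definition}
An \emph{isomonodromic family of parabolic bundles} consists of
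\begin{enumerate}
\item a holomorphic vector bundle $\cE$ on $\cC$ with a flat logarithmic connection $\nabla\colon\cE\to\Omega^1_{\cC}(\log\cD)\otimes\cE$;
\item a decreasing, left continuous family of subsheaves $(\cE_\alpha)_{0\leq\alpha\leq 1}$ with $\cE_0=\cE$ and $\cE_1=\cE(-\cD)$, such that each $\cE_\alpha/\cE_1$ is a subbundle of $\cE|_{\cD}$ and $\nabla\cE_\alpha\subset\Omega^1_{\cC}(\log\cD)\otimes\cE_\alpha$.
\end{enumerate}
We write $E_b$ for the parabolic bundle induced on the fiber over $b\in\cT$.
\end{definition}

Every logarithmic connection on one fiber extends to a pair $(\cE,\nabla)$ as in (1) (see \cite[\S2]{LL}), and one can always take $\cE_\alpha=\cE(-\cD)$ for $\alpha>0$. Parabolic semistability is a Zariski open condition in families (see \cite{MY}, and \cite[\S6]{LL} for the present situation). Thus
\begin{equation}\label{eqn:Z}
Z(\cE)=\{b\in\cT : E_b\text{ is not parabolically semistable}\}
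\end{equation}
is a closed analytic subset of $\cT$.

\begin{ex}\label{ex:Deligne}
Let $\rho$ be a representation of $\pi_1(\cC\setminus\cD)$. Let $\cE_\alpha$ be the logarithmic extension of the associated flat bundle whose residues have eigenvalues with real part in $[\alpha,\alpha+1)$ \cite{Deligne}. This defines an isomonodromic family $\cE(\rho)$. Its members have parabolic degree zero by the residue theorem, and each $\cE_\alpha$ is an exact functor of $\rho$.
\end{ex}

\subsection{Positivity of Hodge bundles}

Suppose that a local system on $C\setminus D$ underlies a polarized complex variation of Hodge structure. Let $F^\bullet$ be its Hodge filtration, and let $\theta^j\colon F^j/F^{j+1}\to\Omega^1\otimes F^{j-1}/F^j$ be the maps induced by the connection. The growth of the Hodge metric near $D$ defines the par abolic structure of Example~\ref{ex:Deligne}. Each $F^j$ extends to a subbundle of Deligne's extension, and Griffiths' curvature formula gives
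\begin{equation}\label{eqn:Griffiths}
\pardeg F^j=c\int_{C\setminus D}|\theta^j|^2
\end{equation}
with a universal constant $c>0$. For these facts we refer to \cite{Simpson} and \cite[\S4]{LL}.

\subsection{Surfaces with a spectral gap}

We write $\lambda_1(C)$ for the first non-zero eigenvalue of the Laplacian on functions.

\begin{thm}[Mirzakhani, Mirzakhani--Petri]\label{thm:surfaces}
There is an absolute constant $\lambda>0$ such that, for every $R>0$ and all sufficiently large $g$, some compact hyperbolic surface $C$ of genus $g$ has $\lambda_1(C)>\lambda$ and injectivity radius greater than $R$.
\end{thm}

Indeed, choose $C$ at random for the Weil--Petersson measure and let $g\to\infty$. The Cheeger constant, and hence $\lambda_1$, exceeds an absolute positive constant with probability tending to one \cite[\S4]{Mirzakhani}. The number of primitive closed geodesics of length at most $2R$ converges to a Poisson variable \cite{MP}, so the probability that there is none has a positive limit. We fix $\lambda$ from now on.

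\subsection{Heat kernels of unitary local systems}\label{sec:heat}

Let $S\subset C$ be finite, put $X=C\setminus S$, and let $\bV$ be a unitary local system on $X$. We view $\bV$ as a flat hermitian bundle with connection $\nabla=\partial+\db$. Put $Q(v)=\|\nabla v\|^2$, and let $H^1_0$ be the completion of the compactly supported smooth sections for the norm $(\|v\|^2+Q(v))^{1/2}$. Let $\Delta$ be the self-adjoint operator associated with $Q$ on $H^1_0$, and put $P_t=e^{-t\Delta}$. Since $\nabla$ is flat, integration by parts gives
\begin{equation}\label{eqn:energy}
Q(v)=2\|\db v\|^2\qquad (v\in H^1_0).
\end{equation}
A finite set has capacity zero: there are compactly supported functions $0\leq\chi_k\leq1$ on $X$ with $\chi_k\to1$ pointwise and $\|d\chi_k\|\to0$. Hence every bounded, locally Lipschitz section with $Q(v)<\infty$ belongs to $H^1_0$. For the same reason, the scalar heat kernel of $X$ is the heat kernel $k_t(x,y)$ of $C$.

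The kernel of $P_t$ is
\begin{equation}\label{eqn:FK}
P_t(x,y)=\sum_\gamma h_t(\gamma)\,U^{\bV}_\gamma,\qquad h_t(\gamma)\geq0,\qquad \sum_\gamma h_t(\gamma)=k_t(x,y).
\end{equation}
Here $\gamma$ runs over the homotopy classes of paths in $X$ from $y$ to $x$, and $U^{\bV}_\gamma$ is parallel transport. The number $h_t(\gamma)$ is the minimal heat kernel of the universal cover of $X$, evaluated at the endpoints of a lift of $\gamma$; it does not depend on $\bV$. This is the flat case of the covariant Feynman--Kac formula, and it follows from the method of images applied to Dirichlet problems on an exhaustion of $X$.

The quantity that we shall estimate from both sides is
\[ m_t(x)=\sup\big\{\,|\db P_tw(x)| : w\in L^2(X,\bV),\ \|w\|\leq1\,\big\}. \]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eqn:mkernel}
m_t(x)^2\leq\int_X\|\db_xP_t(x,y)\|_{\mathrm{op}}^2\,dy.
\end{equation}

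Suppose that the ball $B(x,1)$ is embedded and disjoint from $S$. Then every smooth section $u$ on it satisfies
\begin{equation}\label{eqn:elliptic}
|u(x)|^2+|\nabla u(x)|^2\leq c_0\sum_{j=0}^2\|\Delta^ju\|^2_{L^2(B(x,1))}
\end{equation}
with an absolute constant $c_0$. To see that $c_0$ is independent of the rank, choose a flat orthonormal frame and add up the interior elliptic estimates for the components of $u$.

\begin{lemma}\label{lem:scalar}
Assume that $\lambda_1(C)>\lambda$ and that the injectivity radius of $C$ is greater than $1$. Let $A=4\pi(g-1)$ be the area of $C$. There are absolute constants $c_1,c_2$ such that
\begin{enumerate}
\item $k_t(x,y)\leq A^{-1}+c_1e^{-\lambda t}$ for $t\geq1$ and all $x,y\in C$;
\item $m_t(x)^2\leq c_2(A^{-1}+e^{-\lambda t})$ for $t\geq2$, provided that $B(x,1)\cap S=\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
The number $k_1(x,x)$ is the squared norm of the functional $w\mapsto e^{-\Delta/2}w(x)$ on $L^2(C)$. By \eqref{eqn:elliptic} it is bounded by an absolute constant. The eigenfunction expansion gives $|k_t(x,y)-A^{-1}|\leq e^{-\lambda(t-1)}\sup_zk_1(z,z)$, which proves (1).

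Let $\|w\|\leq1$ and $0\leq j\leq2$. We have $\Delta^jP_tw=P_{t-1}(\Delta^jP_1w)$, and $\|\Delta^jP_1w\|\leq1$ by the spectral theorem. By \eqref{eqn:FK} and the Cauchy--Schwarz inequality, $|\Delta^jP_tw(y)|^2\leq k_{2t-2}(y,y)$ for all $y\in X$. Since $2t-2\geq t$, assertion (2) follows from (1) and \eqref{eqn:elliptic}.
\end{proof}

\section{Proofs}\label{sec:proofs}

The analytic part of the proof takes place in the following situation.

\begin{setup}\label{setup}
Let $R\geq2$.
\begin{itemize}
\item $C$ is a compact hyperbolic surface of genus $g$ and area $A=4\pi(g-1)$, with $\lambda_1(C)>\lambda$ and injectivity radius greater than $R$.
\item $S$ is a finite subset of a ball $B(q,1)\subset C$, and $X=C\setminus S$.
\item $\bE$ is a unitary local system of rank $r$ on $X$. The symbols $P_t$ and $m_t$ refer to the local system $\bV=\End\bE$, with the Hilbert--Schmidt metric.
\item A point $p\in X$ is called \emph{polar} if $\End\bE$ has a holomorphic section on $X\setminus\{p\}$ which is bounded near $S$ and has a pole of order exactly one at $p$.
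\end{itemize}
\end{setup}

\subsection{Proof of Corollary~\ref{cor:VHS}}

We first explain how the corollary follows from Theorem~\ref{thm:main}. Let $\rho_1,\dots,\rho_k$ be the composition factors of $\rho$. By the theorem,
\[ Z=Z(\cE(\rho_1))\cup\dots\cup Z(\cE(\rho_k)) \]
is a proper closed analytic subset of $\cT$. For $b\notin Z$, the member $E_b$ of the family $\cE(\rho)$ is an iterated extension of semistable parabolic bundles of degree zero. It is therefore semistable of degree zero.

Suppose that $\rho$ underlies a polarized complex variation of Hodge structure at such a point $b$. Then $\pardeg F^j\leq0$ for all $j$, so all the maps $\theta^j$ vanish by \eqref{eqn:Griffiths}. The Hodge filtration is then flat, and so are the Hodge decomposition and the Hodge metric. Hence $\rho$ is unitary. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

Let $R$ be the number given for $\epsilon$ by Proposition~\ref{prop:main} below. Take $g_0(\epsilon)$ large enough for both that proposition and Theorem~\ref{thm:surfaces}. Let $\mathcal U\subset\cT$ be the set of pointed curves $(C,D)$ such that $C$ is as in Set-Up~\ref{setup} and $D\subset B(q,1)$ for some $q\in C\setminus D$. This set is open and non-empty. Since the locus \eqref{eqn:Z} is closed and analytic, it suffices to find one $b\in\mathcal U$ such that $E_b$ is semistable.

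\medskip
\textbf{Step 1}. We choose $b$ so that all subbundles of $E_b$ deform. By the \emph{type} of a subbundle we mean its rank, its degree, and the dimensions of its intersections with the parabolic flags. There are countably many types. The subbundles of a given type in the various $E_b$ form a locally closed subspace of a relative Quot space over $\cT$. Stratify these subspaces into countably many complex manifolds. By Sard's theorem, some $b\in\mathcal U$ is a regular value for the projections of all these manifolds to $\cT$. Taking local sections of the projections, we see that every subbundle of $E_b$ extends to a subbundle of $\cE$, of constant type, over the preimage of a neighborhood of $b$.

Write $(C,D)$ for the fiber over $b$, and $E=E_b$. Assume, for a contradiction, that $E$ is not semistable. Let $F\subset E$ be the first step of its Harder--Narasimhan filtration, and let $\cF\subset\cE$ be an extension of $F$ as above.

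\medskip
\textbf{Step 2}. We construct homomorphisms from $F$ to $E/F$ with one simple pole. Put $W=T_{\cC}(-\log\cD)|_C$. The second fundamental form of $\cF$ restricts to an $\cO_C$-linear map
\[ \sigma\colon W\to\Hom(F,E/F),\qquad \sigma(\xi)s=\nabla_\xi s \bmod \cF. \]
Its values are parabolic homomorphisms. Indeed, a local section of $F\cap E_\alpha$ extends to one of $\cF\cap\cE_\alpha$ because the type is constant, and $\nabla_\xi$ preserves $\cE_\alpha$. Consider the exact sequence
\[ 0\to T_C(-D)\to W\to T_b\cT\otimes\cO_C\to0. \]
The restriction of $\sigma$ to $T_C(-D)$ is not zero, since otherwise $F$ would be a flat subbundle, contradicting irreducibility. Let $p\notin D\cup\{q\}$ be a point at which this restriction does not vanish; only finitely many points are excluded.

The connecting map $T_b\cT\to H^1(C,T_C(-D))$ is the Kodaira--Spencer isomorphism. Therefore the map $H^1(C,T_C(-D))\to H^1(C,W)$ is zero. If $z$ is a coordinate at $p$, it follows that $z^{-1}\partial_z$ is the principal part of a global section $\xi_p$ of $W(p)$. Then
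\[ \sigma(\xi_p)\colon F\to(E/F)(p) \]
is a parabolic homomorphism, and it is non-zero by the choice of $p$.

\medskip
\textbf{Step 3}. We pass to a unitary local system. Refine the Harder--Narasimhan filtration of $E$ to a filtration with stable graded pieces. Put $S=D\cup\{q\}$. By Theorem~\ref{thm:MS}, the direct sum of the graded pieces gives a unitary local system $\bE$ of rank $r$ on $X=C\setminus S$. It does not depend on $p$.

Take the first step of the filtration of $F$ on which $\sigma(\xi_p)$ is non-zero, and then the first step of the filtration of $(E/F)(p)$ which contains its image. We obtain a non-zero parabolic homomorphism
\[ \phi\colon F'\to G'(p), \]
where $F'$ and $G'$ are graded pieces of $F$ and $E/F$. Since $\mu(F')>\mu(G')$, the map $\phi$ must have a pole at $p$. It is bounded near $D$ because it is parabolic. Near $q$ its norm is $O(|z|^{\mu(F')-\mu(G')})$, so it is bounded there too. Extending $\phi$ by zero on the other summands of $\bE$, we see that $p$ is polar.

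Thus all but finitely many points of $X$ are polar. This contradicts Proposition~\ref{prop:main}. \qed

\subsection{Sections with one simple pole}

It remains to prove the following analytic statement.

\begin{prop}\label{prop:main}
For every $\epsilon>0$ there are $R\geq2$ and $g_1$ with the following property. In Set-Up~\ref{setup}, if $g\geq g_1$ and $r\leq(\frac18-\epsilon)g$, then infinitely many points of $X$ are not polar.
\end{prop}

We need two lemmas. The first says that $m_t$ is large at a polar point, whatever the rank may be.

\begin{lemma}\label{lem:local}
Let $T\geq2$ and $0<\delta<1$. There is $R=R(T,\delta)\geq2$ such that, in Set-Up~\ref{setup}, every polar point $p$ at distance greater than $R$ from $S$ satisfies
\[ \int_T^\infty m_t(p)^2\,dt\geq\frac{(1-\delta)^2}{16\pi}. \]
\end{lemma}

\begin{proof}
Identify $B(p,R)$ with the disk $\{|z|<a\}$, where $a=\tanh(R/2)$, with the metric $4|dz|^2/(1-|z|^2)^2$. Trivialize $\End\bE$ over it by a flat orthonormal frame. Let $\phi$ be a section showing that $p$ is polar, and let $\theta/z$ be its principal part, so that $\theta\neq0$. Define
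\[ v=\begin{cases}\phi-\theta/z+\theta\bar z/a^2&\text{on }B(p,R),\\ \phi&\text{on }X\setminus B(p,R).\end{cases} \]
The two expressions agree on $|z|=a$. Thus $v$ is bounded and locally Lipschitz, and it is harmonic on $B(p,R)$.

Near a point of $S$ with coordinate $\zeta$, choose a multivalued flat orthonormal frame which diagonalizes the monodromy. As $\phi$ is bounded, its components have the form $\zeta^\alpha f(\zeta)$, with $0\leq\alpha<1$ and $f$ holomorphic at $0$. Such functions have finite Dirichlet integral near $0$. Hence $v\in H^1_0$.

The form $\db v$ equals $a^{-2}\theta\,d\bar z$ on $B(p,R)$ and vanishes elsewhere. We have $\int_{|z|<a}|d\bar z|^2=2\pi a^2$, and $|d\bar z|^2=\frac12$ at $p$. Using \eqref{eqn:energy}, we get
\begin{equation}\label{eqn:v}
Q(v)=\frac{4\pi|\theta|^2}{a^2}>0,\qquad |\db v(p)|^2=\frac{|\theta|^2}{2a^4}\geq\frac{Q(v)}{8\pi}.
\end{equation}

Next we show that $\db P_{2T}v(p)$ is close to $\db v(p)$, using finite propagation speed as in \cite{CGT}. Put
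\[ w_s=\cos(s\sqrt\Delta)\,v-v. \]
Since $v$ is harmonic on $B(p,R)$, this is a finite energy solution of the wave equation on that ball with zero initial data. So $w_s$ vanishes on $B(p,1)$ for $|s|\leq R-1$. For every $s$, the spectral theorem gives $\|w_s\|\leq|s|\,Q(v)^{1/2}$. Let $\eta(s)=(8\pi T)^{-1/2}e^{-s^2/8T}$. Then $\int\eta(s)\cos(s\xi)\,ds=e^{-2T\xi^2}$, and $\int\eta^{(2j)}=0$ for $j\geq1$. Consequently
\[ P_{2T}v-v=\int_{\mathbb R}\eta(s)w_s\,ds,\qquad \Delta^jP_{2T}v=(-1)^j\int_{\mathbb R}\eta^{(2j)}(s)w_s\,ds\quad(j=1,2). \]
On $B(p,1)$ we have $\Delta v=0$, so for $j=0,1,2$,
\[ \|\Delta^j(P_{2T}v-v)\|_{L^2(B(p,1))}\leq Q(v)^{1/2}\int_{|s|\geq R-1}|s\,\eta^{(2j)}(s)|\,ds. \]
These integrals depend only on $T$ and $R$, and tend to zero as $R\to\infty$. By \eqref{eqn:elliptic} and \eqref{eqn:v}, we can choose $R=R(T,\delta)$ such that
\begin{equation}\label{eqn:lower}
|\db P_{2T}v(p)|^2\geq(1-\delta)^2\,\frac{Q(v)}{8\pi}.
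\end{equation}

As $t\to\infty$, the section $P_tv$ converges in $L^2$ to a flat section, and $\Delta^jP_tv\to0$ for $j\geq1$. By \eqref{eqn:elliptic}, $\db P_tv(p)\to0$. Since $\frac{d}{dt}P_{2t}v=-2P_t\Delta P_tv$, we obtain
\[ |\db P_{2T}v(p)|\leq2\int_T^\infty m_t(p)\,\|\Delta P_tv\|\,dt. \]
The spectral theorem gives $\int_0^\infty\|\Delta P_tv\|^2dt=Q(v)/2$. By the Cauchy--Schwarz inequality,
\[ |\db P_{2T}v(p)|^2\leq2\,Q(v)\int_T^\infty m_t(p)^2\,dt. \]
Comparing this with \eqref{eqn:lower} proves the lemma.
\end{proof}

The second lemma bounds $m_t$ on average. Note that its right-hand side involves the rank of $\bE$, and not the rank of $\End\bE$.

\begin{lemma}\label{lem:logdet}
Let $T_1,\kappa>0$, and suppose that $A\,k_t(x,y)\leq\kappa$ for all $x,y\in X$ and all $t\geq T_1$. Then
\[ \int_{T_1}^\infty\!\int_Xm_t(x)^2\,dx\,dt\leq\frac{(1+\kappa)^2}{2}\,r. \]
\end{lemma}

\begin{proof}
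Fix $y\in X$. Let $\mathbb H$ be the unitary local system on $X$ with fibers $\mathbb H_x=\Hom(\bE_y,\bE_x)$ and inner product $\langle Y,Y'\rangle=\tr(Y'^*Y)$. For a path $\gamma$ from $y$ to $x$, let $U_\gamma\in\mathbb H_x$ be parallel transport in $\bE$. Define $M_t(x)\in\End\mathbb H_x$ by
\[ M_t(x)\,Y=A\sum_\gamma h_t(\gamma)\,\langle Y,U_\gamma\rangle\,U_\gamma. \]
This operator is hermitian and positive semi-definite. Since $|U_\gamma|^2=r$, we have
\begin{equation}\label{eqn:trace}
\tr M_t(x)=rA\,k_t(x,y).
\end{equation}
By \eqref{eqn:FK}, $M_t(x)$ is the heat kernel of the local system $\End\mathbb H$, applied to a fixed vector in the fiber at $y$. In particular $M_t$ lies in the domain of the Laplacian of $\End\mathbb H$, and $\frac{d}{dt}M_t=-\Delta M_t$ in $L^2$ for $t>0$.

\medskip
\textbf{Step 1}. We bound a weighted energy of $M_t$. Put $N=(1+M_t)^{-1}$ and
\[ \Psi(t)=\int_X\log\det(1+M_t(x))\,dx. \]
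Since $0\leq\log\det(1+M_t)\leq\tr M_t$, equation \eqref{eqn:trace} gives $0\leq\Psi(t)\leq rA$. The function $M\mapsto\log\det(1+M)$ has bounded first and second derivatives on the positive semi-definite cone, so we may differentiate under the integral sign. The section $N$ is smooth and bounded, and $\nabla N=-N(\nabla M_t)N$ is in $L^2$. Hence $N\in H^1_0$, and
\[ \Psi'(t)=-\int_X\tr(N\Delta M_t)=\int_X\big|N^{1/2}(\nabla M_t)N^{1/2}\big|^2=2\int_X\big|N^{1/2}(\db M_t)N^{1/2}\big|^2. \]
The last equality holds because $\partial M_t$ is the adjoint of $\db M_t$. Therefore
\begin{equation}\label{eqn:entropy}
\int_{T_1}^\infty\!\int_X\big|N^{1/2}(\db M_t)N^{1/2}\big|^2\,dx\,dt\leq\frac{rA}{2}.
\end{equation}

\medskip
\textbf{Step 2}. We show that for $t\geq T_1$ and $x\in X$,
\begin{equation}\label{eqn:pointwise}
A\,\|\db_xP_t(x,y)\|_{\mathrm{op}}\leq(1+\kappa)\,\big|N^{1/2}(\db M_t)N^{1/2}\big|(x).
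\end{equation}
Take $u\in\End\bE_x$ and $w\in\End\bE_y$ with $|u|=|w|=1$, and extend $u$ to a flat section near $x$. Define a flat local section $L$ of $\End\mathbb H$ by $L(Y)=u^*Yw$. Since $\langle LU_\gamma,U_\gamma\rangle=\langle U_\gamma wU_\gamma^{-1},u\rangle$, formula \eqref{eqn:FK} gives
\[ \tr(LM_t)=A\,\langle P_t(\,\cdot\,,y)w,u\rangle. \]
Applying $\db$ and the Cauchy--Schwarz inequality, we get
\[ A\,\big|\langle\db_xP_t(x,y)w,u\rangle\big|\leq\big|N^{-1/2}LN^{-1/2}\big|\cdot\big|N^{1/2}(\db M_t)N^{1/2}\big|. \]
With $M=M_t(x)$, the square of the first factor on the right is
\[ \tr(LL^*)+\tr(LML^*)+\tr(L^*ML)+\tr(MLML^*). \]
We estimate the four terms. First, $\tr(LL^*)=|u|^2|w|^2=1$. Next, because the $U_\gamma$ are unitary, we have $|LU_\gamma|=|u^*U_\gamma w|\leq1$ and $|L^*U_\gamma|=|uU_\gamma w^*|\leq1$. Hence
\[ \tr(LML^*)=A\sum_\gamma h_t(\gamma)\,|LU_\gamma|^2\leq\kappa, \]
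and likewise $\tr(L^*ML)\leq\kappa$. Finally, $|\langle LU_\gamma,U_{\gamma'}\rangle|=|\langle U_\gamma w,uU_{\gamma'}\rangle|\leq|w||u|=1$, so
\[ \tr(MLML^*)=A^2\sum_{\gamma,\gamma'}h_t(\gamma)h_t(\gamma')\,|\langle LU_\gamma,U_{\gamma'}\rangle|^2\leq\kappa^2. \]
The sum of the four terms is at most $(1+\kappa)^2$, which proves \eqref{eqn:pointwise}.

\medskip
Combining \eqref{eqn:entropy} and \eqref{eqn:pointwise}, we find that for each $y\in X$,
\[ \int_{T_1}^\infty\!\int_X\|\db_xP_t(x,y)\|_{\mathrm{op}}^2\,dx\,dt\leq\frac{(1+\kappa)^2\,r}{2A}. \]
Now integrate over $y$ and use \eqref{eqn:mkernel}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
The constants are chosen in the following order. First take $0<\delta<\frac13$ such that
\begin{equation}\label{eqn:delta}
\frac{(1-3\delta)(1-\delta)}{2(2+\delta)^2}>\frac18-\epsilon.
\end{equation}
With $c_1,c_2$ as in Lemma~\ref{lem:scalar}, take $T\geq2$ such that $c_2\lambda^{-1}e^{-\lambda T}\leq\delta/(32\pi)$. Let $R=R(T,\delta)$ be given by Lemma~\ref{lem:local}. Put
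\[ T_1=\lambda^{-1}\log(c_1A/\delta),\qquad X'=\{p\in C:\operatorname{dist}(p,q)>R+1\}. \]
We have $T_1=O(\log g)$, and the area of $C\setminus X'$ is bounded in terms of $R$. So we can take $g_1$ such that, for $g\geq g_1$,
\[ T_1\geq T,\qquad \frac{c_2T_1}{A}\leq\frac{\delta}{32\pi},\qquad \operatorname{area}(X')\geq(1-\delta)\,4\pi g. \]

Every $p\in X'$ is at distance greater than $R$ from $S$. By Lemma~\ref{lem:scalar}(2),
\[ \int_T^{T_1}m_t(p)^2\,dt\leq\frac{c_2T_1}{A}+\frac{c_2e^{-\lambda T}}{\lambda}\leq\frac{\delta}{16\pi}. \]
If $p\in X'$ is polar, Lemma~\ref{lem:local} therefore gives
\[ \int_{T_1}^\infty m_t(p)^2\,dt\geq\frac{(1-\delta)^2-\delta}{16\pi}\geq\frac{1-3\delta}{16\pi}. \]
Suppose that all but finitely many points of $X$ are polar, and integrate this inequality over $X'$. By Lemma~\ref{lem:scalar}(1), we may apply Lemma~\ref{lem:logdet} with $\kappa=1+\delta$. We obtain
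\[ \frac{(1-3\delta)(1-\delta)}{4}\,g\leq\frac{(2+\delta)^2}{2}\,r. \]
By \eqref{eqn:delta}, this contradicts $r\leq(\frac18-\epsilon)g$.
\end{proof}

\begin{remark}\label{rem:sharp}
The conclusion of Proposition~\ref{prop:main} fails on every curve for $r=g+2$. Let $G$ be the universal extension
\[ 0\to\cO_C(-q)\to G\to H^1(C,\cO_C(-q))\otimes\cO_C\to0, \]
of rank $g+1$ and degree $-1$. A non-zero subsheaf of non-negative degree would map isomorphically onto a trivial summand of the quotient, which is impossible since $H^0(C,G)=0$. Thus every non-zero subsheaf has degree at most $-1$, and $G$ is stable. The map $H^1(C,\cO_C(-q))\to H^1(C,G)$ is zero, so for every $p\neq q$ there is a section of $G$ whose only singularity is a simple pole at $p$. Let $\bE$ be the local system attached to $\cO_C\oplus G$ by Theorem~\ref{thm:MS}. Then every point of $C\setminus\{q\}$ is polar. A superlinear version of Theorem~\ref{thm:main} would therefore have to use more than the homomorphisms constructed in Step~2 of its proof.
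\end{remark}

\end{document}
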